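\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\CC}{{\bf C}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Abar}{{\overline{A}}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\frakp}{{\mathfrak p}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\GL}{GL}
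\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}

\title[CM points over composita of fields of bounded degree]{Finiteness of CM points over the compositum of all number fields of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Q^{(d)}$ be the compositum of all number fields of degree at most $d$. We show that, up to geometric isomorphism, only finitely many CM abelian varieties of dimension at most $3$ and CM K3 surfaces of Picard rank at least $16$ are defined over $\Q^{(d)}$, and we bound the Brauer groups of these surfaces. The same holds in every dimension and rank for CM fields with abelian or maximal Galois group, and for all CM fields under GRH. For quartic and sextic CM fields, we remove GRH from the theorem of Louboutin and Okazaki that the exponent of the class group tends to infinity. As an application, only finitely many curves of genus at least $2$ have a Jacobian that is isogenous over $\Q^{(d)}$ to a product of CM elliptic curves. The analytic input is the recent zero-free half-plane for Dirichlet $L$-functions.
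\end{abstract}

\maketitle

\section{Introduction}
Let $g$ and $d$ be positive integers. Tsimerman's lower bound for Galois orbits~\cite{Tsimerman} shows that the moduli space $\mathcal{A}_g$ of principally polarised abelian varieties has only finitely many CM points of degree at most $d$. Orr and Skorobogatov~\cite{OS} deduced that the abelian varieties of dimension $g$ and the K3 surfaces that are of CM type and defined over number fields of degree at most $d$ fall into finitely many geometric isomorphism classes. This gave the CM case of the conjectures of Shafarevich~\cite{Shafarevich} on N\'eron--Severi lattices and of V\'arilly-Alvarado~\cite{VA} on Brauer groups.

All these varieties are defined over a single field, namely the compositum $\Q^{(d)}$ of all number fields of degree at most $d$. Bombieri and Zannier~\cite{BZ} asked whether Northcott's theorem remains true over this infinite extension. The same can be asked of the finiteness theorems above.

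\begin{question}\label{q:main}
Up to geometric isomorphism, are there only finitely many CM abelian varieties of dimension $g$, and only finitely many K3 surfaces of CM type, over $\Q^{(d)}$?
\end{question}

Kawaguchi and Pazuki~\cite{KP} have used weighted heights to construct uncountably many infinite extensions of $\Q$ with finitely many CM moduli. For $\Q^{(d)}$, a lower bound on the size of Galois orbits is not enough, since this field has elements of arbitrarily large degree. What is bounded is the \emph{exponent} of its Galois group. Question~\ref{q:main} is therefore tied to the following older problem.

\begin{question}[Louboutin--Okazaki~\cite{LO}]\label{q:LO}
As $E$ ranges over the CM fields of a given degree, does the exponent of the class group of $E$ tend to infinity?
\end{question}

The Generalised Riemann Hypothesis (GRH) gives a positive answer to Question~\ref{q:LO}, see~\cite{BK,Weinberger} for quadratic fields and~\cite{LO,AD} in general. These proofs need small primes that split in $E$. A recent preprint of OpenAI~\cite{OpenAI} proves that Dirichlet $L$-functions have no zeros with real part greater than $7/8$. We use this theorem throughout. It supplies the small primes when $E$ is abelian over $\Q$, but it says nothing about the Dedekind zeta function of, for instance, a non-Galois quartic CM field.

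In this paper we answer both questions for a class of CM fields that we call \emph{admissible} (Definition~\ref{def:adm}), for which abelian $L$-functions turn out to be enough. By Lemma~\ref{lem:examples}, this class contains
\begin{itemize}
\item all CM fields of degree at most $6$, and all abelian CM fields;
\item all \emph{Weyl} CM fields, i.e.\ those of degree $2n$ whose Galois closure has the largest possible degree $2^n\cdot n!$;
\item all CM fields of degree twice an odd prime that have no imaginary quadratic subfield.
\end{itemize}
For the remaining CM fields we only obtain an answer under GRH.

\begin{thm*}[Corollary of Theorem~\ref{thm:ab}]
Up to geometric isomorphism, there are only finitely many CM abelian varieties of dimension $g$ over $\Q^{(d)}$ whose geometrically simple factors have admissible CM fields. The condition on the CM fields is automatic for $g\leq 3$, and under GRH it can be dropped for all $g$.
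\end{thm*}

Our bounds are effective. Define the \emph{exponent} of a number field to be the exponent of the Galois group of its Galois closure over $\Q$. For subfields of $\Q^{(d)}$ it divides $d!$.

\begin{thm*}[Theorem~\ref{thm:K3}]
Let $X$ be a K3 surface of CM type over a number field $k$ of exponent at most $e$. Suppose that its CM field is admissible, as is the case if $\rank\NS\Xbar\geq 16$, or that GRH holds. Then
\[|\disc\NS\Xbar|\leq (2e)^{c\cdot e}\qquad\text{and}\qquad \#\frac{\Br X}{\Br_0X}\leq (2e)^{c\cdot e}\]
for an absolute constant $c$. For given $e$, there are only finitely many possibilities for $\Xbar$.
\end{thm*}

\begin{thm*}[Theorem~\ref{thm:class}]
Let $E$ be an admissible CM field of degree $2n$ and discriminant $\Delta_E$, and let $e$ be the exponent of its class group. Then
\[\log|\Delta_E|\ll_n e\cdot\log (2e).\]
In particular, Question~\ref{q:LO} has a positive answer in degrees $4$ and $6$, and for Weyl CM fields of every degree.
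\end{thm*}

Ekedahl and Serre~\cite{ES} asked whether the genus of a curve is bounded if its Jacobian is isogenous to a product of elliptic curves. This is open, see~\cite{Auffarth}. Our last result settles the CM case over $\Q^{(d)}$, for isogenies defined over that field.

\begin{thm*}[Corollary of Theorem~\ref{thm:ES}]
Up to geometric isomorphism, there are only finitely many curves over $\Q^{(d)}$, of all genera $g\geq 2$ together, whose Jacobian is isogenous over $\Q^{(d)}$ to a product of CM abelian varieties of dimension at most $3$.
\end{thm*}

\begin{remark}
Finite exponent is equivalent to a bound on the local degrees that is uniform in the prime~\cite{Checcoli}, and this uniformity is needed. Let $K_1,K_2,\ldots$ be distinct imaginary quadratic fields such that the first $i$ primes are inert in $K_i$. An inert prime of $K_i$ is principal, so it splits completely in the Hilbert class field of $K_i$. The compositum of these class fields thus has finite local degree at every prime, but contains infinitely many singular moduli.
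\end{remark}

The idea of bounding a discriminant by means of a generator of a power of a small prime comes from~\cite{BK,Weinberger,LO,AD}, and the conditional parts of our results are close in spirit to those papers and to the work of Ullmo and Yafaev~\cite{UY} on Galois orbits. Our main observation is that split primes are not needed. It suffices to have, for each irreducible constituent of a certain Artin representation, one small prime whose Frobenius fixes a non-zero vector (Lemma~\ref{lem:separate}). A fixed vector can often be forced by the value of the determinant, which is a Dirichlet character. The same fact about orthogonal matrices underlies the jump character of Costa, Elsenhans and Jahel~\cite{CEJ}. We use neither the averaged Colmez formula nor isogeny estimates. The application to curves follows the strategy of Kukulies~\cite{Kukulies}, who played the Faltings height against bad reduction at small primes.

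\subsection{Notation and terminology}
Number fields are subfields of $\Qbar\subset\CC$. For a number field $k$ and a variety $X$ over $k$:
\[
\begin{array}{rl}
\Gamma_k & \textrm{is the Galois group $\Gal(\Qbar/k)$},\\
\Delta_k & \textrm{is the discriminant of $k$},\\
\Xbar & \textrm{is the base change of $X$ to $\Qbar$},\\
\Br_0X & \textrm{is the image of $\Br k$ in $\Br X$}.
\end{array}
\]
A \emph{CM algebra} is a finite product of CM fields. For a CM algebra $E$:
\[
\begin{array}{rl}
\calO_E & \textrm{is the maximal order of $E$},\\
\Sigma_E & \textrm{is the set of homomorphisms $\tau:E\to\Qbar$},\\
V_E & \textrm{is the space of functions $\phi:\Sigma_E\to\Q$ with $\phi(\bar\tau)=-\phi(\tau)$}.
\end{array}
\]
The space $V_E$ has dimension $[E:\Q]/2$, and $\Gamma_\Q$ acts on it by $(\gamma\phi)(\tau)=\phi(\gamma^{-1}\tau)$. We view a finite place $w$ of $\Qbar$ as an additive valuation, and give its decomposition group $D_w\subset\Gamma_\Q$ the Haar measure of mass $1$. By GRH we mean the Riemann hypothesis for all Dedekind zeta functions. Implied constants are effective and depend only on the indicated parameters.

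Residue field extensions are cyclic, so in a number field of exponent $e$ all residue degrees are at most $e$. In an extension of degree $b$ of such a field they are at most $b\cdot e$.

\section{Admissible CM algebras and small primes}\label{sec:primes}

\begin{defn}\label{def:adm}
Let $W$ be a representation of $\Gamma_\Q$ over $\Q$ with finite image $G$. We call $W$ \emph{admissible} if there is a coset of $[G,G]$ in $G$ each of whose elements fixes a non-zero vector of $W$. A CM algebra $E$ is \emph{admissible} if every irreducible constituent of $V_E$ is admissible.
\end{defn}

Since $V_{E\times E'}=V_E\oplus V_{E'}$, a product of admissible CM fields is admissible.

\begin{lemma}\label{lem:examples}
A CM field $E$ of degree $2n$ is admissible in each of the following cases:
\begin{enumerate}
\item $E$ is abelian over $\Q$;
\item $n\leq 3$;
\item $E$ is a Weyl CM field;
\item $n$ is an odd prime and $E$ has no imaginary quadratic subfield.
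\end{enumerate}
\end{lemma}

\begin{proof}
A representation with abelian image is admissible, which gives (1). A real matrix $\gamma$ of finite order with $\det(-\gamma)=-1$ has the eigenvalue $1$. The determinant is constant on cosets of $[G,G]$, so $W$ is also admissible if $\dim W$ is odd or if $\det W$ is non-trivial. A finite subgroup of $\mathrm{SL}_2(\Q)$ is abelian. Hence every non-zero $W$ of dimension at most $3$ is admissible, which gives (2). In case (3), $V_E$ is the standard representation of the group of signed permutation matrices, which is irreducible with non-trivial determinant.

In case (4), the image of $\Gamma_\Q$ is transitive on the $n$ pairs $\{\tau,\bar\tau\}$, so it contains an element of order $n$ that permutes them cyclically. Under this element, $V_E\cong\Q\oplus\Q(\zeta_n)$. If $V_E$ were reducible, it would therefore contain a stable line. The character of this line is $-1$ on complex conjugation and trivial on the stabiliser of any $\tau$, so it would define an imaginary quadratic subfield of $E$. Thus $V_E$ is irreducible of odd dimension.
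\end{proof}

\begin{remark}
A Galois CM field whose group is the quaternion group of order $8$ is not admissible, since only the identity fixes a non-zero vector of $V_E$.
\end{remark}

\begin{theorem}[OpenAI~\cite{OpenAI}]\label{thm:QRH}
Neither the Riemann zeta function nor any Dirichlet $L$-function has a zero with $\operatorname{Re}s>7/8$.
\end{theorem}

The next lemma is standard.

\begin{lemma}\label{lem:explicit}
Let $L(s)$ be a primitive Dirichlet $L$-function or a Dedekind zeta function, of degree $r$ and conductor $\mathfrak{q}$, with no zeros in $\operatorname{Re}s>7/8$. Write $-L'(s)/L(s)=\sum_j a(j)j^{-s}$, and let $\epsilon\in\{0,1\}$ be the order of the pole of $L$ at $1$. Then, for $x\geq 2$,
\[\sum_{j\leq x}a(j)\cdot\Bigl(1-\frac{j}{x}\Bigr)=\frac{\epsilon\cdot x}{2}+O_r\bigl(x^{8/9}\cdot\log(2\mathfrak{q})\bigr).\]
\end{lemma}

\begin{proof}
The sum equals
\[\frac{1}{2\pi i}\int_{\operatorname{Re}s=2}-\frac{L'(s)}{L(s)}\cdot\frac{x^s}{s(s+1)}\,ds.\]
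Let $8/9\leq\operatorname{Re}s\leq 2$ and put $\mathcal{L}=\log(\mathfrak{q}(|s|+2))$. By \cite[Proposition~5.7]{IK},
\[\frac{L'(s)}{L(s)}+\frac{\epsilon}{s-1}=\sum_{|s-\rho|<1}\frac{1}{s-\rho}+O_r(\mathcal{L}),\]
where the sum runs over $O_r(\mathcal{L})$ non-trivial zeros $\rho$. Each satisfies $|s-\rho|\geq 1/72$, so the right-hand side is $O_r(\mathcal{L})$. Now move the line of integration to $\operatorname{Re}s=8/9$.
\end{proof}

\begin{proposition}\label{prop:primes}
Let $E$ be a CM algebra of degree at most $2n$. Suppose that $E$ is admissible or that GRH holds. Let $D\geq 3$ be a multiple of $\disc\calO_E$ and let $W$ be an irreducible constituent of $V_E$. Then there is a prime $p\nmid D$ with
\[p\ll_n(\log D)^9\]
such that $W^{D_w}\neq 0$ for all places $w$ above $p$.
\end{proposition}

\begin{proof}
Let $N$ be the field cut out by $W$. It has degree at most $2^n\cdot n!$ and is unramified outside $D$, so $\log|\Delta_N|\ll_n\log D$.

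Suppose first that $W$ is admissible, and let $M$ be the maximal abelian subfield of $N$. The coset in Definition~\ref{def:adm} is an element $\delta\in\Gal(M/\Q)$, and it suffices to find a small prime $p\nmid D$ whose Frobenius in $M$ is $\delta$. The characters $\chi$ of $\Gal(M/\Q)$ have conductor at most $|\Delta_N|$, and by Theorem~\ref{thm:QRH} we may apply Lemma~\ref{lem:explicit} to each $L(s,\chi)$. Proper prime powers contribute $O(\sqrt{x})$ to the sum, and powers of primes dividing $D$ contribute $O(\log D\cdot\log x)$. Orthogonality of characters gives
\begin{equation}\label{eq:primes}
\sum_{\substack{p\leq x,\ p\nmid D\\ \mathrm{Frob}_p=\delta}}\Bigl(1-\frac{p}{x}\Bigr)\cdot\log p=\frac{x}{2[M:\Q]}+O_n(x^{8/9}\cdot\log D).
\end{equation}
This is positive when $x$ is a sufficiently large multiple of $(\log D)^9$.

Under GRH, apply Lemma~\ref{lem:explicit} to the Dedekind zeta function of $N$ instead. Discarding the same terms gives \eqref{eq:primes} with $M=N$ and $\delta=1$.
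\end{proof}

\section{Bounds on discriminants and exponents of class groups}\label{sec:disc}
In this section we isolate the properties of Frobenius endomorphisms that we need, and show that they bound the discriminant of any order containing them.

\begin{defn}
A \emph{separating type} on a CM algebra $E$ is a function $m:\Sigma_E\to\Z$ such that $m(\tau)+m(\bar\tau)$ is independent of $\tau$, and such that the functions $\gamma\mapsto m(\gamma\tau)$ on $\Gamma_\Q$, for $\tau\in\Sigma_E$, are pairwise distinct.
\end{defn}

\begin{defn}\label{def:system}
Let $\calO$ be an order in a CM algebra $E$ and let $f\geq 1$. A \emph{Frobenius system of degree $f$} for $\calO$ consists of a separating type $m$ and, for each prime $p$ and each place $w$ of $\Qbar$ above $p$, an element $\pi_w\in\calO_E$ and a power $q_w$ of $p$ with $1<q_w\leq p^f$, such that
\begin{enumerate}
\item[(a)] $|\tau(\pi_w)|\leq q_w$ for all $\tau\in\Sigma_E$;
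\item[(b)] $\pi_w\in\calO\otimes\Z_\ell$ for all primes $\ell\neq p$;
\item[(c)] $w(\tau(\pi_w))=w(q_w)\cdot\int_{D_w}m(\delta\tau)\,d\delta$ for all $\tau\in\Sigma_E$.
\end{enumerate}
\end{defn}

\begin{lemma}\label{lem:separate}
Fix a Frobenius system for an order in $E$. Let $P$ be a set of primes such that every irreducible constituent $W$ of $V_E$ satisfies $W^{D_w}\neq0$ for some place $w$ above a prime of $P$. Then for all $\tau\neq\tau'$ in $\Sigma_E$ there is a place $w$ above a prime of $P$ with $\tau(\pi_w)\neq\tau'(\pi_w)$.
\end{lemma}

\begin{proof}
Let $G$ be the finite quotient through which $\Gamma_\Q$ acts on $\Sigma_E$, and let $G$ act on functions $h:G\to\Q$ by $(\gamma h)(x)=h(\gamma^{-1}x)$. The linear map that sends a function $\phi$ on $\Sigma_E$ to the function
\[x\longmapsto\phi(x\tau)-\phi(x\tau')\]
on $G$ is equivariant and kills the constants. Let $h$ be the image of $m$ and let $U$ be the $\Q[G]$-module generated by $h$. Since $m$ is separating, $U\neq 0$. Since $m$ differs from an element of $V_E$ by a constant, every irreducible constituent of $U$ is a constituent of $V_E$. Hence $U^{D_w}\neq0$ for some $w$ above a prime $p\in P$.

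Suppose that $\tau(\pi_w)=\tau'(\pi_w)$ for all $w$ above $p$. Then $x\tau(\pi_w)=x\tau'(\pi_w)$ for all $x\in G$, and (c) gives
\[\int_{D_w}h(\delta x)\,d\delta=0.\]
In other words, the projector $e_w$ onto the $D_w$-invariants kills $h$, for every $w$ above $p$. These projectors are permuted by conjugation, so each $e_w$ kills every translate $\gamma h$. Thus $U^{D_w}=e_wU=0$ for all $w$ above $p$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:disc}
Let $E$ be a CM algebra of degree at most $2n$. Suppose that $E$ is admissible or that GRH holds. If an order $\calO\subset E$ has a Frobenius system of degree $f$, then
\[\log|\disc\calO|\ll_n f\cdot\log(2f).\]
\end{proposition}

\begin{proof}
Let $D=3|\disc\calO|\geq 9$. Apply Proposition~\ref{prop:primes} to each constituent of $V_E$ to obtain a set $P$ as in Lemma~\ref{lem:separate}, consisting of primes $p\nmid D$ with $p\ll_n(\log D)^9$. For $p\in P$ the order $\calO$ is maximal at $p$. Hence $\pi_w\in\calO$ for all $w$ above $p$, by (b).

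Let $t\leq 2n^2$ be the number of unordered pairs of distinct elements of $\Sigma_E$. By Lemma~\ref{lem:separate}, we can choose $\pi_1,\ldots,\pi_t$ among these $\pi_w$ so that, for all $\tau\neq\tau'$, the polynomial
\[\sum_{i=1}^t\bigl(\tau(\pi_i)-\tau'(\pi_i)\bigr)\cdot z^{i-1}\]
is non-zero. Some integer $0\leq z\leq t^2$ is a root of none of these polynomials. The element $\theta=\sum_i z^{i-1}\pi_i$ of $\calO$ then has distinct images under the elements of $\Sigma_E$, so $\Z[\theta]$ has finite index in $\calO$. By (a), $|\tau(\theta)|\ll_n(\max P)^f$ for all $\tau$. Therefore
\[\log|\disc\calO|\leq\sum_{\tau\neq\tau'}\log|\tau(\theta)-\tau'(\theta)|\ll_n f\cdot\log\max P.\]
This gives $\log D\ll_n f\cdot\log\log D$, and hence $\log D\ll_n f\cdot\log(2f)$.
\end{proof}

The following example of a separating type serves both for class groups and for K3 surfaces. Let $E$ be a CM field and let $\sigma\in\Sigma_E$. Put $m_\sigma=1+\mathbf{1}_{\sigma}-\mathbf{1}_{\bar\sigma}$. This is separating, because $m_\sigma(\gamma\tau)=2$ if and only if $\gamma\tau=\sigma$.

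\begin{lemma}\label{lem:K3type}
Let $w$ be a finite place of $\Qbar$ and let $\frakp$ be the prime of $E$ induced by $w\circ\sigma$. Let $a\geq 1$, and suppose that $u\in E$ satisfies $u\bar u=1$ and $u\calO_E=(\frakp/\bar\frakp)^a$. Put $q_w=(N\frakp)^a$ and $\pi_w=q_w\cdot u$. Then $\pi_w$ lies in $\calO_E$ and satisfies \textup{(a)} and \textup{(c)} for $m=m_\sigma$.
\end{lemma}

\begin{proof}
The ideal $\bar\frakp^a$ divides $q_w$, and all conjugates of $u$ have absolute value $1$. This gives integrality and (a). The embeddings $\tau$ for which $w\circ\tau$ induces $\frakp$ form the orbit $D_w\sigma$, which has $[E_\frakp:\Q_p]$ elements. Both
\[\frac{w(\tau(\frakp^a))}{w(q_w)}\qquad\text{and}\qquad\int_{D_w}\mathbf{1}_\sigma(\delta\tau)\,d\delta\]
are equal to $[E_\frakp:\Q_p]^{-1}$ for $\tau$ in this orbit, and to $0$ otherwise. The same holds for $\bar\frakp$ and $\bar\sigma$, and (c) follows.
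\end{proof}

\begin{theorem}\label{thm:class}
Let $E$ be an admissible CM field of degree $2n$ whose class group has exponent $e$. Then $\log|\Delta_E|\ll_n e\cdot\log(2e)$.
\end{theorem}

\begin{proof}
Fix $\sigma\in\Sigma_E$. For $w$ and $\frakp$ as in Lemma~\ref{lem:K3type}, let $\alpha$ generate $\frakp^e$ and take $u=\alpha/\bar\alpha$. This defines a Frobenius system of degree $2n\cdot e$ for $\calO_E$, so Proposition~\ref{prop:disc} applies.
\end{proof}

\section{Abelian varieties of CM type}\label{sec:ab}
Let $A$ be an abelian variety of CM type over a number field. Then $\Abar$ is isogenous to $\prod_iA_i^{n_i}$, where the $A_i$ are simple and pairwise non-isogenous, with primitive CM types $(E_i,\Phi_i)$. Put $E=\prod_iE_i$ and $\Phi=\bigsqcup_i\Phi_i\subset\Sigma_E$. We call $E$ the \emph{CM algebra of $A$}. The centre $\calO_A$ of $\End(\Abar)$ is the order consisting of the elements of $E$ that preserve the lattice $\mathrm{H}_1(A(\CC),\Z)$.

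\begin{lemma}\label{lem:absystem}
Let $k$ be a number field whose residue degrees are all at most $f$. Let $A/k$ be an abelian variety of CM type with good reduction everywhere and with all its endomorphisms defined over $k$. Then $\calO_A$ has a Frobenius system of degree $f$.
\end{lemma}

\begin{proof}
Let $m$ be the indicator function of $\Phi$. Suppose that $\tau\in\Sigma_{E_i}$ and $\tau'\in\Sigma_{E_j}$ give the same function $\gamma\mapsto m(\gamma\tau)$. As the types are primitive, the stabiliser of this function under right translation has fixed field $\tau(E_i)$, and also $\tau'(E_j)$. Thus $\tau'^{-1}\tau$ is an isomorphism between $(E_i,\Phi_i)$ and $(E_j,\Phi_j)$, and so $i=j$. A primitive type has no non-trivial automorphism, since it would be induced from the fixed field. Hence $\tau=\tau'$, and $m$ is separating.

Given $w$, let $v$ be the place of $k$ below it and let $q_w$ be the norm of $v$. The Frobenius endomorphism of the reduction of $A$ at $v$ comes from an element $\pi_w\in\calO_E$, see \cite[\S7]{ST}. Its conjugates have absolute value $q_w^{1/2}$, which gives (a). It preserves the Tate module $T_\ell A$ for $\ell\neq p$, which gives (b). The Shimura--Taniyama formula \cite[Lemme~5]{Tate} states that
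\begin{equation}\label{eq:ST}
\frac{w(\tau(\pi_w))}{w(q_w)}=\frac{\#(\Phi\cap D_w\tau)}{\#D_w\tau},
\end{equation}
which is (c).
\end{proof}

\begin{lemma}\label{lem:JZ}
There are only finitely many abelian varieties $A/\Qbar$ of CM type with $\dim A$ and $|\disc\calO_A|$ bounded.
\end{lemma}

\begin{proof}
By Hermite's theorem there are finitely many possibilities for $(\calO_A,\Phi)$. For each of them, the Jordan--Zassenhaus theorem leaves finitely many possibilities for the $\calO_A$-module $\Lambda=\mathrm{H}_1(A(\CC),\Z)$. The complex structure on $\Lambda\otimes\R$ is given by the element of $E\otimes\R$ determined by $\Phi$, so these data determine $A$.
\end{proof}

\begin{theorem}\label{thm:ab}
Let $A$ be an abelian variety of CM type and dimension $g$ over a number field $k$ of exponent at most $e$. Suppose that the CM algebra of $A$ is admissible or that GRH holds. Then
\[\log|\disc\calO_A|\ll_g e\cdot\log(2e).\]
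For given $g$ and $e$, there are only finitely many possibilities for $\Abar$.
\end{theorem}

\begin{proof}
Over $k(A[12])$, all endomorphisms of $A$ are defined~\cite{Silverberg} and $A$ has good reduction everywhere~\cite{ST}. The residue degrees of this field are at most $e\cdot\#\GL_{2g}(\Z/12\Z)$. Now combine Lemma~\ref{lem:absystem}, Proposition~\ref{prop:disc} and Lemma~\ref{lem:JZ}.
\end{proof}

\begin{cor}
The coarse moduli space $\mathcal{A}_g$ has only finitely many $\Q^{(d)}$-points of CM type with admissible CM algebra. If $g\leq3$ or GRH holds, it has only finitely many $\Q^{(d)}$-points of CM type.
\end{cor}

\begin{proof}
Choosing a level $3$ structure, we can represent such a point by an abelian variety over an extension of its residue field of degree at most $\#\GL_{2g}(\Z/3\Z)$. This extension has exponent bounded in terms of $g$ and $d$, so Theorem~\ref{thm:ab} applies. An abelian variety has finitely many principal polarisations up to automorphisms~\cite{NN}.
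\end{proof}

\section{K3 surfaces of CM type and their Brauer groups}\label{sec:K3}
Let $X$ be a K3 surface over a number field, with transcendental lattice $T\subset\mathrm{H}^2(X(\CC),\Z(1))$. It is of \emph{CM type} if the algebra $E$ of Hodge endomorphisms of $T\otimes\Q$ is a CM field of degree $\rank T=22-\rank\NS\Xbar$. Let $\sigma\in\Sigma_E$ describe the action of $E$ on $\mathrm{H}^{2,0}$, and let $\calO_X$ be the order of elements of $E$ that preserve $T$. We regard $\widehat{T}=T\otimes\widehat{\Z}$ as a Galois submodule of the \'etale cohomology of $\Xbar$. We need the following form of the main theorem of complex multiplication.

\begin{theorem}[Rizov~\cite{Rizov}, see also~\cite{Valloni}]\label{thm:Rizov}
Let $X$ be a K3 surface of CM type over a number field $k$ containing $\sigma(E)$. Let $\gamma\in\Gamma_k$, and let $s$ be a finite id\`ele of $E$ whose Artin symbol is the restriction of $\gamma$. Then $\gamma$ acts on $\widehat{T}$ as multiplication by $u\cdot(s/\bar s)^{\pm1}$ for some $u\in E$ with $u\bar u=1$. The sign depends only on normalisations.
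\end{theorem}

\begin{theorem}\label{thm:K3}
Let $X$ be a K3 surface of CM type over a number field $k$ of exponent at most $e$. Suppose that $E$ is admissible or that GRH holds. Then the logarithms of
\[|\disc\calO_X|,\qquad|\disc\NS\Xbar|,\qquad\#(\Br\Xbar)^{\Gamma_k},\qquad\#\frac{\Br X}{\Br_0X}\]
are all $O(e\cdot\log(2e))$. For given $e$, there are only finitely many possibilities for $\Xbar$.
\end{theorem}

\begin{proof}
Finite subgroups of $\GL_{20}(\Z)$ have bounded order. Hence there is an extension $k'/k$ of bounded degree that contains $\sigma(E)$ and is such that $\Gamma_{k'}$ acts trivially on $\NS\Xbar$. Its residue degrees are at most $f$, where $f\ll e$.

\medskip
\paragraph{\textbf{Step 1: the order $\calO_X$}}
Let $w$ be a place above $p$, and let $v$ be the place of $k'$ below it. Let $s$ be the norm to $E$ of the id\`ele of $k'$ given by a uniformiser at $v$. Then $s$ is trivial away from $p$, and its ideal is $\frakp^a$, where $(N\frakp)^a$ is the norm of $v$. Apply Theorem~\ref{thm:Rizov} to a lift $\gamma_w\in\Gamma_{k'}$ of the Artin symbol of this uniformiser. We obtain $u_w\in E$ such that $\gamma_w$ acts as $u_w$ on $T_\ell=T\otimes\Z_\ell$ for all $\ell\neq p$.

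Since $\gamma_w$ is an automorphism of $\widehat{T}$, the id\`ele $u_w\cdot(s/\bar s)^{\pm1}$ is a unit at every finite place. After inverting $\gamma_w$ and $u_w$ if necessary, we thus have $u_w\calO_E=(\frakp/\bar\frakp)^a$. By Lemma~\ref{lem:K3type}, the elements $\pi_w=q_w\cdot u_w$ form a Frobenius system of degree $f$ for $\calO_X$. Proposition~\ref{prop:disc} gives the first bound.

\medskip
\paragraph{\textbf{Step 2: the N\'eron--Severi lattice and the Brauer group}}
Apply Proposition~\ref{prop:primes} with $D=|\disc\calO_X|$, and then Lemma~\ref{lem:separate} to the pair $\sigma,\bar\sigma$. This gives a place $w$ with $\pi_w\notin\Q$, and hence $u_w\neq1$, above a prime $p\ll(e\cdot\log(2e))^9$. Repeating this with $p\cdot D$ in place of $D$ gives a second such place, with a different residue characteristic. For either place, the integer $N_w=|N_{E/\Q}(\pi_w-q_w)|$ satisfies
\[0<N_w\leq(2q_w)^{20},\qquad\text{and so}\qquad\log N_w\ll e\cdot\log(2e).\]

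Let $\ell$ be a prime different from the residue characteristic of $w$. The index of $(u_w-1)T_\ell^\vee$ in the dual lattice $T_\ell^\vee$ is the $\ell$-part of $N_w$. As $\mathrm{H}^2$ is unimodular, the discriminant groups of $T$ and $\NS\Xbar$ are isomorphic Galois modules. Hence $\gamma_w$ acts trivially on $T_\ell^\vee/T_\ell$, that is, $(u_w-1)T_\ell^\vee\subset T_\ell$. It follows that the $\ell$-part of $\disc\NS\Xbar$ divides $N_w$.

By the Kummer sequence, the $\ell$-primary part of $\Br\Xbar$ is $T_\ell^\vee\otimes\Q_\ell/\Z_\ell$. Its subgroup of $\gamma_w$-invariants is isomorphic to $T_\ell^\vee/(u_w-1)T_\ell^\vee$, so its order also divides $N_w$. Using both places, we see that $\disc\NS\Xbar$ and $\#(\Br\Xbar)^{\Gamma_k}$ divide the product of the two integers $N_w$. Finally, the kernel of $\Br X/\Br_0X\to(\Br\Xbar)^{\Gamma_k}$ injects into $\mathrm{H}^1(k,\NS\Xbar)$. This group has bounded order, because $\Gamma_k$ acts through a group of bounded order on a lattice of rank at most $20$.

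\medskip
\paragraph{\textbf{Step 3: finiteness}}
By Step 1 and the Jordan--Zassenhaus theorem, we may fix $E$, $\sigma$ and the lattice $T\subset E$. Let $F$ be the maximal totally real subfield of $E$. The intersection form on $T$ is $\operatorname{Tr}_{E/\Q}(\alpha x\bar y)$ for some $\alpha\in F^\times$. Integrality confines $\alpha$ to a fixed lattice in $F$, and Step 2 bounds $|N_{F/\Q}(\alpha)|$. So there are finitely many possibilities for the ideal $\alpha\calO_F$. Multiplying $\alpha$ by the square of a unit of $\calO_X\cap F$ does not change the Hodge isometry class of $T$, and these squares have finite index in $\calO_F^\times$. Hence $T$ lies in finitely many Hodge isometry classes. Each class is the transcendental lattice of only finitely many projective K3 surfaces, see \cite[Proposition~5.3]{BM}.
\end{proof}

\begin{remark}
The bounds in Theorem~\ref{thm:K3} do not depend on $[k:\Q]$. Passing to the limit over the finite subextensions of $\Q^{(d)}$, we see that they also hold for $k=\Q^{(d)}$, with $e=d!$.
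\end{remark}

\section{Curves with decomposable CM Jacobians}\label{sec:ES}
In this section we use the fact that the constant in Proposition~\ref{prop:disc} depends on the degree of the CM algebra but not on the dimension of the abelian variety. We write $h_F$ for the stable Faltings height.

\begin{lemma}\label{lem:height}
Let $C$ be a smooth projective curve of genus $g\geq2$ over a number field $k$, whose Jacobian $J$ has good reduction everywhere. For a finite place $v$, let $g_v$ be the largest genus of a geometric component of the stable reduction of $C$ at $v$. Then
\[12\cdot h_F(J)\geq\frac{2}{[k:\Q]}\sum_v(g-g_v)\cdot\log Nv-O(g).\]
\end{lemma}

\begin{proof}
The minimal regular model of $C$ is semistable, and the dual graphs of its geometric fibres are trees. Let $\delta_v$ be the number of nodes in the geometric fibre at $v$. A node has type $i\leq g/2$ if it separates the fibre into parts of genus $i$ and $g-i$. The arithmetic Noether formula~\cite{Faltings,MB} reads
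\[12\cdot h_F(J)=\frac{1}{[k:\Q]}\Bigl(\omega^2+\sum_v\delta_v\cdot\log Nv+\sum_{\iota:k\to\CC}\delta(C_\iota)\Bigr)+O(g).\]
Wilms~\cite{Wilms} has shown that $\delta(C_\iota)>-2g\log(2\pi^4)$. Zhang~\cite{Zhang} has shown that $\omega^2\geq\sum_v\varepsilon_v\cdot\log Nv$, where for a tree $\varepsilon_v$ is the sum of $4i(g-i)/g-1$ over the nodes. So each node of type $i$ contributes at least $2i$ to $\delta_v+\varepsilon_v$.

The tree has a vertex all of whose branches have genus at most $g/2$. The types of the nodes on the corresponding component add up to at least $g-g_v$. Hence $\delta_v+\varepsilon_v\geq2(g-g_v)$, and the result follows.
\end{proof}

\begin{theorem}\label{thm:ES}
Let $r,e\in\Z_{>0}$. Suppose that $r\leq3$ or that GRH holds. Consider the smooth projective curves of genus at least $2$, over number fields $k$ of exponent at most $e$, whose Jacobian is $k$-isogenous to a product of CM abelian varieties of dimension at most $r$. These curves fall into finitely many $\Qbar$-isomorphism classes.
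\end{theorem}

\begin{proof}
In this proof, all constants and finite sets depend only on $r$ and $e$. Let $C/k$ be such a curve, of genus $g$, with Jacobian $J$ isogenous to $\prod_jB_j$. By Theorem~\ref{thm:ab}, the $\overline{B}_j$ lie in a finite set. Hence so does the CM algebra $E$ of $J$.

Let $k'$ be the Galois closure over $\Q$ of the compositum of the fields $k(B_j[12])$. Its Galois group over the Galois closure of $k$ embeds in a power of $\GL_{2r}(\Z/12\Z)$, so the exponent $e'$ of $k'$ is bounded. Over $k'$, the product $\prod_jB_j$ has good reduction everywhere and all its endomorphisms are defined. The same is therefore true of $J$. By Lemma~\ref{lem:absystem} and Proposition~\ref{prop:disc}, the order $\calO_J$ lies in a finite set. We may thus fix $\calO_J$ and $e'$.

Let $\Lambda=\mathrm{H}_1(J(\CC),\Z)$ and $b=[\calO_E:\calO_J]$. The inclusion $\Lambda\subset\calO_E\Lambda$ defines an isogeny $\overline{J}\to A_0$ of degree dividing $b^{2g}$. Since $\calO_E\Lambda$ is a direct sum of fractional ideals, $A_0$ is a product of at most $g$ simple abelian varieties with CM by maximal orders, taken from a finite set. Hence
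\begin{equation}\label{eq:upper}
h_F(J)\leq h_F(A_0)+g\cdot\log b\leq c_1\cdot g.
\end{equation}

Let $p\nmid e'\cdot\disc\calO_J$ be a prime whose Frobenius acts on $\Sigma_E$ as complex conjugation. By the Chebotarev density theorem there are infinitely many such primes. All primes of $E$ above $p$ have local degree $2$. So the $p$-divisible group of any reduction of $A_0$ above $p$ is a product of groups of height $2$, and these have slope $1/2$ by \eqref{eq:ST}. As $p\nmid b$, the reduction of $J$ at any place $v\mid p$ of $k'$ has $a$-number $g$. The components of positive genus of the stable reduction of $C$ are therefore superspecial. By Ekedahl's theorem \cite[Theorem~1.1]{Ekedahl}, a superspecial curve has genus at most $p(p-1)/2$. In particular, $g_v\leq g/2$ if $g\geq p^2$.

Since $p\nmid e'$, the inertia groups at $p$ in $\Gal(k'/\Q)$ are cyclic, of order at most $e'$. Thus $\sum_{v\mid p}\log Nv\geq[k':\Q]\cdot(\log p)/e'$. Let $P$ be a finite set of such primes. If $g\geq(\max P)^2$, then Lemma~\ref{lem:height} and \eqref{eq:upper} give
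\[\frac{g}{e'}\sum_{p\in P}\log p\leq c_2\cdot g,\]
with $c_2$ independent of $P$. Choosing $P$ with $\sum_{p\in P}\log p>c_2\cdot e'$, we conclude that $g<(\max P)^2$.

Now Lemma~\ref{lem:JZ} shows that $\overline{J}$ lies in a finite set. The theorem follows from the finiteness of principal polarisations~\cite{NN} and Torelli's theorem.
\end{proof}

\end{document}
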